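\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\title[Topological finiteness for Poincar\'e--Einstein fillings]{Topological finiteness for Poincar\'e--Einstein fillings in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed $3$-manifold with nonnegative Yamabe constant, which is not conformal to a flat manifold, is the conformal infinity of Einstein metrics on at most finitely many $4$-manifolds. Nothing is assumed on the topology, the Weyl curvature or the renormalized volume of these fillings. The result is uniform under $C^2$ perturbations of the boundary metric, and it fails for flat tori.

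When the boundary has bounded geometry and uniformly positive scalar curvature, we also show that the Betti numbers of any filling are bounded linearly by the volume of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology of Einstein manifolds with prescribed conformal infinity. Let $M$ be a closed connected $3$-manifold with a smooth metric $h$. A \emph{filling} of $(M,h)$ is a compact connected $4$-manifold $\overline X$ with $\partial\overline X=M$, together with a metric $g$ on its interior $X$ such that
$$\Ric_g=-3g$$
and such that, for some defining function $s$ of the boundary, $s^2g$ extends to a smooth metric on $\overline X$ which induces $h$ on $M$. This notion depends only on the conformal class of $h$. These Poincar\'e--Einstein metrics were introduced by Fefferman and Graham \cite{FG}, and Graham and Lee \cite{GL} constructed them for all metrics close to the round sphere. We say that two fillings have the same \emph{type} if there is a diffeomorphism between the underlying compact manifolds which is the identity on $M$.

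The conformal infinity does not determine the type. For instance, Hawking and Page \cite{HP} found that $S^1\times S^2$, with a short circle, is filled by both $S^1\times B^3$ and $B^2\times S^2$. In the AdS/CFT correspondence one sums over all the fillings of a given boundary (see \cite{Wi,An05}), which raises the question whether only finitely many types occur. In general the answer is negative. Flat tori have infinitely many types of fillings \cite{An03}, and Craig \cite{Cr} obtained further infinite families by Dehn filling.

We study this question when the Yamabe constant of $h$ is nonnegative, that is, when $h$ is conformal to a metric of nonnegative scalar curvature. In this case $\pi_1(M)\to\pi_1(\overline X)$ is onto, by the work of Witten and Yau \cite{WY} and of Cai and Galloway \cite{CG}, but this gives no control on the second homology. The topology of the filling is understood for the round sphere \cite{Qi,DJ,LQS}, when the Yamabe constant is almost maximal \cite{LQS}, and when it is positive and the renormalized volume is large \cite{CQY}. The compactness theorems of Anderson \cite{An08} and of Chang, Ge and Qing \cite{ChG,CGQ,ChG2} concern metrics on a fixed $4$-manifold, under further topological or analytic assumptions.

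For closed Einstein $4$-manifolds, Cheeger and Naber \cite{CN}, building on \cite{AC}, proved that bounds on the Einstein constant, the diameter and the volume leave finitely many diffeomorphism types. Their estimates apply to each noncollapsed unit ball of a filling. However, a filling has infinite volume, and the width of the collar in which it looks hyperbolic could a priori be arbitrarily small. Topology could then escape to infinity along a sequence of fillings with the same boundary.

We treat both the collar and its complement by means of the Bishop--Gromov volume ratio. In Proposition~\ref{prop:blowup} we show that this ratio is almost constant, over all radii, at every point which is close to the boundary on the scale of $h$. This produces a collar of definite width. The rest of the filling has bounded diameter unless the boundary is flat, and its topology changes only at the scales where the volume ratio drops. We obtain the following result.

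\begin{theorem}\label{thm:main}
Let $h$ be a smooth metric on a closed connected $3$-manifold. Assume that $h$ has nonnegative Yamabe constant and is not conformal to a flat metric. Then $h$ has a $C^2$-neighborhood $\mathcal U$ such that the fillings of all the smooth metrics in $\mathcal U$ belong to finitely many types.
\end{theorem}

These are the conformal classes for which Anderson \cite{An08} studied properness of the boundary map on a fixed manifold. As far as we know, finiteness of the number of manifolds was open for a general conformal class of positive Yamabe constant. By the examples mentioned above, neither assumption on $h$ can be dropped (see also Remark~\ref{rem:tori}). If the Yamabe constant of $h$ vanishes, then $\mathcal U$ may contain metrics of negative Yamabe constant.

On the sphere, Theorem~\ref{thm:main} gives the following statement.

\begin{corollary}\label{cor:sphere}
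Let $\mathcal K$ be a $C^2$-compact set of smooth metrics on $S^3$ with nonnegative Yamabe constant. Up to diffeomorphism, there are only finitely many closed $4$-manifolds $N$ such that $N$ minus an open ball carries a filling of some metric in $\mathcal K$. In particular, $B^4\,\#\,k(S^2\times S^2)$ carries no such filling when $k$ is large.
\end{corollary}

Our estimate near the boundary depends only on the local geometry of $h$, and so it also applies to families of unbounded volume. We say that $h$ has \emph{$K$-bounded geometry} if $|\Rm_h|\le K$ and $\inj(h)\ge 1/K$, and we denote its scalar curvature by $R_h$.

\begin{theorem}\label{thm:linear}
For every $K\ge1$ there is $C=C(K)$ with the following property. If $(M,h)$ has $K$-bounded geometry and $R_h\ge 1/K$, then every filling of $(M,h)$ satisfies, for every field $\mathbb F$,
$$\sum_{i}b_i(X;\mathbb F)\le C\vol(M,h).$$
\end{theorem}

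Linear growth is attained by the finite covers of a hyperbolic handlebody of genus two whose conformal infinity has positive Yamabe constant. Our proofs use compactness and do not give explicit constants.

\section{Notation and preliminaries}\label{sec:prelim}

Let $(X,g)$ be a filling of $(M,h)$, and let $d$ be the distance of $g$. By \cite{FG,GL}, a neighborhood of $M$ in $\overline X$ can be identified with $M\times[0,\tau]$ in such a way that
\begin{equation}\label{eq:normal}
g=\frac{ds^2+h_s}{s^2},\qquad h_s=h-s^2\Big(\Ric_h-\frac{R_h}{4}h\Big)+O(s^3).
\end{equation}
The number $\tau$ and the error term depend on the filling, and we never assume any uniformity for them. We set $\rho=s$ on this collar and $\rho=\tau\exp d(\,\cdot\,,\{s=\tau\})$ on its complement. The function $\rho$ does not change when $\tau$ is decreased, and $\log\rho$ is $1$-Lipschitz. We call $\max\rho$ the \emph{depth} of the filling. If $h$ is replaced by $\psi^4h$, the new function $\hat\rho$ is such that $\hat\rho/\rho$ extends continuously to $\overline X$ with boundary value $\psi^2$. If $\psi$ is constant, then $\hat\rho=\psi^2\rho$.

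From every $p\in X$ starts a \emph{descending ray}, namely a unit speed geodesic along which $\log\rho$ decreases at unit rate. It converges to a point of $M$, which we call a \emph{foot} of $p$. Outside a closed set of measure zero (the cut locus), $\rho$ is smooth and the foot is unique; we denote it by $\pi(p)$. The function $\rho$ is smooth near every point of a descending ray, except possibly the initial one.

On a complete $4$-manifold or orbifold with $\Ric=-3\kappa g$, where $0\le\kappa\le1$, we set
$$\Theta(p,r)=\frac{\vol B_r(p)}{V_\kappa(r)},$$
where $V_\kappa(r)$ is the volume of a ball of radius $r$ in the simply connected space of curvature $-\kappa$. By the Bishop--Gromov inequality, $\Theta(p,\cdot)$ is nonincreasing. Its limit $\Theta(p,0)$ is $1$ at smooth points and $1/|\Gamma|$ at orbifold points with group $\Gamma$. If $\kappa=0$ and $\Theta(p,\cdot)$ is constant, the space is a cone with vertex $p$ \cite{CC}, and hence it equals $\R^4/\Gamma$.

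The estimate in the next theorem is due to Cheeger and Naber \cite{CN}. Given this estimate, the compactness statement is due to Anderson \cite{An89}, Bando, Kasue and Nakajima \cite{BKN} and Tian \cite{Ti}.

\begin{theorem}[Noncollapsed Einstein $4$-manifolds]\label{thm:orbifold}
Let $(X_k,g_k,p_k)$ be complete pointed $4$-manifolds with $\Ric=-3\kappa_kg_k$, $0\le\kappa_k\le1$, and $\vol B_1(p_k)\ge v>0$. Then
$$\int_{B_1(p_k)}|\Rm|^2\le C(v).$$
A subsequence converges in the pointed Gromov--Hausdorff sense to a complete Einstein orbifold $Z$ with discrete singular set, and the volumes of balls converge. Each singular point is modeled on $\R^4/\Gamma$, where $\Gamma\subset O(4)$ is nontrivial, finite and acts freely on $S^3$. The convergence is smooth on the regular part: there it is realized by embeddings $\phi_k$, defined on an exhaustion of the regular part, such that $\phi_k^*g_k$ converges in $C^\infty_{\rm loc}$.
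\end{theorem}

We use the half-space model $\HH^4=\R^3\times(0,\infty)$. For $a=(y,s)\in\HH^4$ and $z\in\R^3$ we put
$$U_a(z)=\Big(\frac{s}{s^2+|z-y|^2}\Big)^{1/2}.$$
Then $-\Delta U_a=3U_a^5$ and $\int U_a^6=\pi^2/4$. Since $a\mapsto-2\log U_a(z)$ is a Busemann function centered at $z$, we have
\begin{equation}\label{eq:dist}
d_{\HH^4}(a,a')=\sup_{z\in\R^3}\,2\log\frac{U_{a'}(z)}{U_a(z)}.
\end{equation}
The functions $U_a$ are characterized by the theorem of Aubin \cite{Au} and Talenti \cite{Ta}.

\begin{theorem}[Sharp Sobolev inequality]\label{thm:sobolev}
If $v\in L^6(\R^3)$ and $\nabla v\in L^2(\R^3)$, then
$$\int|\nabla v|^2\ge3\Big(\frac{\pi^2}{4}\Big)^{2/3}\Big(\int v^6\Big)^{1/3},$$
with equality only if $v$ is a multiple of some $U_a$.
\end{theorem}

Finally, we recall two topological facts. The first is proved in \cite{Mc}, and the second in \cite{WY} (see also \cite{CG}).

\begin{theorem}[Mapping classes of spherical space forms]\label{thm:mcg}
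A spherical space form $S^3/\Gamma$ has finitely many isotopy classes of diffeomorphisms.
\end{theorem}

\begin{theorem}[Fundamental group of a filling]\label{thm:wy}
If $R_h>0$, then $\pi_1(M)\to\pi_1(\overline X)$ is onto for every filling of $(M,h)$.
\end{theorem}

\section{Proofs}

We begin with two comparison lemmas for a single filling. The first is the Riccati estimate used in \cite{WY,CG,An08}. The second describes the metric induced on $M$ by large spheres around a point. This metric, with its volume and the upper bound on its scalar curvature, was used by Dutta and Javaheri \cite{DJ} and by Li, Qing and Shi \cite{LQS} to bound $\Theta(p,\infty)$ from below by the Yamabe constant. We give proofs of both lemmas in the form that we need.

\begin{lemma}\label{lem:riccati}
Let $(X,g)$ be a filling of $(M,h)$.
\begin{itemize}
\item[(a)] If $y$ is a foot of $p$, then $R_h(y)\rho(p)^2\le24$.
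\item[(b)] In the sense of distributions, $\Delta\log\rho\le-3-\frac14(\min R_h)\rho^2$.
\item[(c)] If $R_h\ge0$, then $\vol\{\rho\ge a\}\le\vol(M,h)/(3a^3)$ for every $a>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Parametrize a descending ray from $p$ to $y$ by $s=\rho\in(0,\rho(p))$, and let $m=\Delta\log\rho+3$ along it. The Riccati equation gives
$$s\,m'=3-|\nabla^2\log\rho|^2\le3-\frac{(m-3)^2}{3}=2m-\frac{m^2}{3}.$$
Hence $f=-m/s^2$ satisfies $f'\ge sf^2/3$, and $f(0^+)=R_h(y)/4$ by \eqref{eq:normal}. If $R_h(y)>0$, then $0<1/f(s)\le4/R_h(y)-s^2/6$ for every $s<\rho(p)$, which proves (a).

In all cases $f\ge R_h(y)/4$. This is (b) away from the cut locus, and the inequality extends across it because $\log\rho$ is locally semiconcave. If $R_h\ge0$, then $m\le0$, so the volume element in the coordinates $(y,s)$ is at most $s^{-4}\,ds\,d\vol_h$ up to the cut locus. This gives (c).
\end{proof}

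\begin{lemma}\label{lem:visual}
Let $(X,g)$ be a filling of $(M,h)$ and let $p\in X$. The function
$$q\mapsto\big(\rho(q)\,e^{d(p,q)}\big)^{-1/2}$$
extends continuously to $\overline X$. Its boundary value $v_p$ is positive and has the following properties.
\begin{itemize}
\item[(a)] $v_q\le e^{d(p,q)/2}v_p$ for all $q\in X$. Moreover $\max v_p=\rho(p)^{-1/2}$, and the maximum is attained at every foot of $p$.
\item[(b)] $v_p\in W^{1,2}(M)$, and $-\Delta_hv_p+\frac18R_hv_p\le3v_p^5$ in the weak sense.
\item[(c)] For every Borel set $A\subset M$ and every $\sigma\in(0,\tau]$,
$$\lim_{r\to\infty}\frac{\vol\big(B_r(p)\cap(A\times(0,\sigma))\big)}{V_1(r)}=\frac4{\pi^2}\int_Av_p^6.$$
In particular $\int_Mv_p^6=\frac{\pi^2}{4}\Theta(p,\infty)\le\frac{\pi^2}{4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Decrease $\tau$ so that $\tau<\rho(p)$ and so that, on $\{s\le\tau\}$, we have $h/2\le h_s\le2h$ and $\nabla^2\log s\le-\frac12(g-(d\log s)^2)$. Set $b(y,s)=d(p,(y,s))+\log s$. By the triangle inequality, $b$ is nondecreasing in $s$.

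Let $s<\sigma<\tau$, and take a minimizing geodesic from $p$ to $(y,s)$. Let $\ell$ be its arclength, measured from the first point at height $\tau$, and let $w$ be the derivative of $-\log\rho$ along it. Then $w(0)\ge0$ and $w'\ge(1-w^2)/2$. So the height decreases from then on, and $\sqrt{1-w^2}\le2e^{-\ell/2}$. The geodesic reaches height $\sigma$ at a point $(y',\sigma)$, at a time $\ell\ge\log(\tau/\sigma)$. Afterwards its projection to $M$ has $h$-speed at most $C\sigma e^{-\ell/2}$. Therefore $d_h(y,y')\le C\sigma\sqrt{\sigma/\tau}$, and
$$b(y,\sigma)\ge b(y,s)\ge b(y',\sigma)\ge b(y,\sigma)-C\sqrt{\sigma/\tau}.$$
Thus $b(\cdot,s)$ converges uniformly, as $s\to0$, to a continuous function $b$, and $v_p=e^{-b/2}$.

The first inequality in (a) is the triangle inequality. Moreover $d(p,q)+\log\rho(q)\ge\log\rho(p)$, with equality along descending rays from $p$, and this gives the rest of (a).

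For (c), the part of the ball at heights bounded away from zero does not contribute to the limit. A point $(y,s)$ belongs to $B_r(p)$ exactly when $s>e^{b(y,s)-r}$, and the volume element is $(1+o(1))s^{-4}\,ds\,d\vol_h$ as $s\to0$. So the numerator is $\frac13e^{3r}\int_Ae^{-3b}+o(e^{3r})$, while $V_1(r)\sim\pi^2e^{3r}/12$.

For (b), let a smooth function $\psi$ touch $v_p$ from above at $y$. Without changing its $2$-jet at $y$, we may assume that $\psi$ is defined on $M$ and that $\psi>v_p$ away from $y$. For the metric $\hat h=\psi^4h$, the corresponding function is $\hat v_p=v_p/\psi$. By (a), $\hat\rho(p)=1$ and $y$ is the foot of $p$ with respect to $\hat h$. Lemma~\ref{lem:riccati}(a) then gives
$$\psi^{-5}(-8\Delta_h\psi+R_h\psi)=R_{\hat h}\le24\qquad\text{at }y.$$
Hence the inequality in (b) holds in the viscosity sense. Since $3v_p^5-R_hv_p/8$ is continuous, it also holds in the sense of distributions (see \cite{Is}). A continuous function whose Laplacian is bounded below belongs to $W^{1,2}$.
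\end{proof}

The next proposition is the main estimate near the boundary. The sign of the scalar curvature plays no role in it. For rigidity results of a related kind, under assumptions on the curvature of a compactification, see \cite{ChG2,LW}.

\begin{proposition}\label{prop:blowup}
Let $X_k$ be fillings of manifolds $(M_k,h_k)$ with $K$-bounded geometry, and let $p_k\in X_k$ satisfy $\sigma_k:=\rho(p_k)\to0$. Let $x_k$ be a foot of $p_k$, and use on $M_k$ the normal coordinates of $\sigma_k^{-2}h_k$ centered at $x_k$. Then $\Theta(p_k,\infty)\to1$. Moreover, a subsequence of $(X_k,p_k)$ converges smoothly to $(\HH^4,(0,1))$, in such a way that
$$\big(y_k,\ \rho(q_k)/\sigma_k\big)\to(y,s)$$
whenever $q_k\in X_k$ converges to $(y,s)\in\HH^4$ and $y_k$ is a foot of $q_k$.
\end{proposition}

\begin{proof}
Replace $h_k$ by $\sigma_k^{-2}h_k$. Then $\rho(p_k)=1$, the curvature of $h_k$ tends to zero and its injectivity radius tends to infinity. In normal coordinates, $h_k$ converges locally uniformly to the Euclidean metric.

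\emph{Step 1: limits of the functions $v_q$.} Let $q_k$ be at bounded distance from $p_k$, let $y_k$ be a foot of $q_k$, and put $v_k=v_{q_k}$. By Lemma~\ref{lem:visual},
$$v_k\le C,\qquad v_k(y_k)\ge v_k(x_k)\ge1/C,\qquad-\Delta_{h_k}v_k\le C.$$
The local maximum principle \cite[Theorem 8.17]{GT} gives, for $x\in M_k$, $r\le1$ and $c\ge0$,
\begin{equation}\label{eq:lmp}
v_k(x)\le c+C\Big(r^{-3}\int_{B_r(x)}(v_k-c)_+^2\Big)^{1/2}+Cr^2.
\end{equation}
Taking $c=0$ and $r$ small, we see that the integrals of $v_k^6$ over $B_1(x_k)$ and over $B_1(y_k)$ are bounded away from zero.

By the Caccioppoli inequality, a subsequence of $v_k$ converges weakly in $W^{1,2}_{\rm loc}(\R^3)$ and strongly in $L^6_{\rm loc}(\R^3)$. The limit $v\ge0$ satisfies
$$v\not\equiv0,\qquad-\Delta v\le3v^5,\qquad\int v^6\le\pi^2/4.$$
Let $\chi$ be a standard cutoff between $B_L$ and $B_{2L}$. Testing with $\chi^2v$, we find
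$$\int|\nabla(\chi v)|^2\le3\int v^6+\int v^2|\nabla\chi|^2\le3\int v^6+C\|v\|_{L^6(\R^3\setminus B_L)}^2.$$
Letting $L\to\infty$ gives $\int|\nabla v|^2\le3\int v^6$. Theorem~\ref{thm:sobolev} now forces $\int v^6=\pi^2/4$ and equality in the Sobolev inequality. Hence $v=U_a$ for some $a\in\HH^4$.

Since $v$ carries all the mass allowed by Lemma~\ref{lem:visual}(c), we obtain
\begin{equation}\label{eq:tight}
\Theta(q_k,\infty)\to1,\qquad\lim_{L\to\infty}\limsup_{k\to\infty}\int_{M_k\setminus B_L(x_k)}v_k^6=0.
\end{equation}
In particular the points $y_k$ stay bounded. If $y'$ is a limit point of $y_k$, we apply \eqref{eq:lmp} with $c=\sup_{B_{2r}(y')}U_a$ and let first $k\to\infty$ and then $r\to0$. This gives $\limsup v_k(y_k)\le U_a(y')$ along the corresponding subsequence. On the other hand, $v_k(y_k)=\max v_k$ and $\liminf\max v_k\ge\max U_a$. The function $U_{(y,s)}$ attains its maximum $s^{-1/2}$ only at $y$, and so
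\begin{equation}\label{eq:feet}
(y_k,\rho(q_k))\to a.
\end{equation}

\emph{Step 2: the limit space.} Step 1 applies to any subsequence, so $\Theta(q_k,\infty)\to1$ whenever $d(p_k,q_k)$ is bounded. By Theorem~\ref{thm:orbifold}, a subsequence of $(X_k,p_k)$ converges to an orbifold $Z$ on which $\Theta(q,r)=1$ for all $q$ and $r$. Then $Z$ is smooth, and it is isometric to hyperbolic space by the equality case of Bishop's inequality.

Apply Step 1 to a countable dense subset of $Z$ and pass to a diagonal subsequence. By Lemma~\ref{lem:visual}(a), we obtain a map $\Phi:Z\to\HH^4$ such that $v_{q_k}\to U_{\Phi(q)}$ in $L^6_{\rm loc}$ whenever $q_k\to q$. By the same lemma and \eqref{eq:dist}, $\Phi$ is $1$-Lipschitz. In view of \eqref{eq:feet}, it remains to prove that $\Phi$ is an isometry.

\emph{Step 3: $\Phi$ preserves distances.} Let $q_k\to q$ and $q_k'\to q'$, with $D=d(q,q')>0$, and fix $\delta>0$. Let $S_k$ be the set of unit vectors $\xi$ at $q_k$ such that $\exp(D\xi)\in B_\delta(q_k')$. By smooth convergence, $S_k$ has normalized measure at least some $c>0$ for large $k$. Set
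$$E_k=\big\{v_{q_k'}^2\ge e^{d(q_k,q_k')-2\delta}\,v_{q_k}^2\big\}\subset M_k,$$
and let $A\subset M_k\setminus E_k$ be compact. If $\sigma$ is small, every $z\in A\times(0,\sigma)$ satisfies
$$D<d(q_k,z)<d(q_k,q_k')+d(q_k',z)-2\delta.$$
So a minimizing geodesic from $q_k$ to $z$ misses $B_\delta(q_k')$, and its initial vector is not in $S_k$. Bishop's bound on the Jacobian of the exponential map and Lemma~\ref{lem:visual}(c) give $\int_Av_{q_k}^6\le(1-c)\pi^2/4$.

Since $A$ is arbitrary, \eqref{eq:tight} shows that, for some $L$, the measure of $E_k\cap B_L(x_k)$ is bounded away from zero. Passing to the limit, we find a point at which $U_{\Phi(q')}^2\ge e^{D-2\delta}U_{\Phi(q)}^2$. By \eqref{eq:dist}, $d_{\HH^4}(\Phi(q),\Phi(q'))\ge D-2\delta$. Thus $\Phi$ preserves distances, and such a map between two copies of $\HH^4$ is an isometry.
\end{proof}

We now smooth the functions $\rho$ and $\pi$. Fix a smooth function $\eta\ge0$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. For a locally bounded measurable function $f$, put
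$$\langle f\rangle(p)=\frac{\int f(q)\,\eta(d(p,q))\,dq}{\int\eta(d(p,q))\,dq}.$$
This is smooth wherever the injectivity radius exceeds $1$. In that region, if the metrics converge smoothly and the functions converge locally uniformly, then the averages converge smoothly. On $\HH^4$, symmetry gives $\langle y\rangle=y$ and $c_0\langle s\rangle=s$ for a constant $c_0\in[e^{-1},e]$. On a filling we define $\tilde\rho=c_0\langle\rho\rangle$, so that
$$\rho/8\le\tilde\rho\le8\rho.$$
Arguing by contradiction with Proposition~\ref{prop:blowup}, we find $\eps_0=\eps_0(K)>0$ such that, in every filling of a metric with $K$-bounded geometry,
\begin{equation}\label{eq:good}
\begin{gathered}
\Theta(\cdot,\infty)\ge\tfrac34,\qquad\inj\ge2,\qquad|\Rm|\le C,\\
\tfrac12\le|\nabla\log\tilde\rho|\le2,\qquad|\nabla^2\log\tilde\rho|\le2
\end{gathered}
\qquad\text{on }\{\rho\le\eps_0\}.
\end{equation}

\begin{lemma}[Uniform collar]\label{lem:collar}
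Let $h_k\to h$ in $C^2(M)$, and let $(X_k,g_k)$ be a filling of $(M,h_k)$. There are $\eps\in(0,\eps_0/100)$, a function $\omega\le1/2$ with $\omega(0^+)=0$, and diffeomorphisms
$$F_k:M\cup\{\tilde\rho\le2\eps\}\to M\times[0,2\eps],$$
equal to the identity on $M$, with the following properties. Where $\rho\ge1/k$, the second component of $F_k$ is $\tilde\rho$ and
\begin{equation}\label{eq:almostiso}
\Big|F_k^*\Big(\frac{ds^2+h_k}{s^2}\Big)-g_k\Big|_{g_k}\le\omega(\rho).
\end{equation}
For each $a>0$, all the derivatives of $F_k$ on $\{\rho\ge a\}$ are bounded uniformly for large $k$.
\end{lemma}

\begin{proof}
The metrics $h_k$ have $K$-bounded geometry for some $K$. Embed $M$ in a Euclidean space, let $\Pi$ be a smooth retraction of a neighborhood onto $M$, and set $F_k=(\Pi\langle\pi\rangle,\tilde\rho)$.

Consider any sequence of points in these fillings along which $\sigma=\rho\to0$, with feet $x$. By Proposition~\ref{prop:blowup}, along a subsequence $(\pi-x)/\sigma$ converges locally uniformly to $Ay$, where $A$ is a linear isometry from $\R^3$ onto a tangent space of $M$ with the limiting metric. Likewise $\rho/\sigma\to s$. Hence $(\Pi\langle\pi\rangle-x)/\sigma\to Ay$ and $\tilde\rho/\sigma\to s$ smoothly. It follows that, for some $\eps>0$, the map $F_k$ is defined on $\{\tilde\rho\le2\eps\}$ and satisfies \eqref{eq:almostiso} there. The bounds on its derivatives follow from \eqref{eq:good} and the interior estimates for Einstein metrics.

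Now fix $k$. Very close to the boundary, the map $(\pi,\rho)$ is the coordinate map of \eqref{eq:normal}, and its rescalings converge smoothly to the same limit. Let $\zeta=\eta(\rho/\tau_k)$, and replace $F_k$ by
$$\Big(\Pi\big(\zeta\pi+(1-\zeta)\langle\pi\rangle\big),\ \zeta\rho+(1-\zeta)\tilde\rho\Big).$$
If $\tau_k<1/k$ is small enough, this map is still a local diffeomorphism. It is smooth up to $M$ and equals the identity on $M$. It maps a compact manifold to $M\times[0,2\eps]$ and takes boundary to boundary, so it is a covering. It has one sheet over $M\times\{0\}$, and therefore it is a diffeomorphism.
\end{proof}

The sign of the Yamabe constant enters the proof of Theorem~\ref{thm:main} only through the next proposition. Its first half is the splitting argument of \cite{CG}, applied to a limit space.

\begin{proposition}\label{prop:depth}
Let $h_k\to h$ in $C^2(M)$, where $h$ is smooth and $R_h\ge0$. If there are fillings $X_k$ of $(M,h_k)$ whose depths $T_k$ tend to infinity, then $h$ is flat.
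\end{proposition}

\begin{proof}
Let $\eps$ and $F_k$ be as in Lemma~\ref{lem:collar}, and let $a=\eps/8$. Choose $o_k$ with $\rho(o_k)=T_k$, and let $p_k$ be the point with $\rho(p_k)=a$ on a descending ray from $o_k$. By \eqref{eq:good} and Theorem~\ref{thm:orbifold}, we may assume that $(X_k,p_k)$ converges to an orbifold $(Z,g,p)$ and that
$$\log\rho\to t,\qquad d(o_k,\cdot)-\log T_k\to\beta$$
locally uniformly. Then $t+\beta\ge0$, with equality at $p$. On the regular part of $Z$, which is connected and contains $p$, Lemma~\ref{lem:riccati}(b) gives $\Delta t\le-3$, and Laplacian comparison gives $\Delta\beta\le3$. By the strong maximum principle, $t=-\beta$. Thus $t$ is smooth on the regular part and $\Delta t=-3$.

Limits of descending rays show that $|\nabla t|=1$. The Bochner formula gives $|\nabla^2t|^2=3$. Since $\nabla^2t$ has trace $-3$ and vanishes on $\nabla t$, we conclude that
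$$\nabla^2t=-(g-dt^2).$$
By \eqref{eq:good}, the set $\{t\le\log a\}$ contains no singular point. Let $N$ be a component of $\{t=\log a\}$. The flow of $-\nabla t$ identifies a component of $\{t\le\log a\}$ with $N\times(0,a]$, with metric
$$g=s^{-2}(ds^2+h_N),\qquad s=e^t,$$
where $h_N$ is complete. The Einstein equation says that $h_N$ is Ricci-flat, and hence flat.

A subsequence of $F_k$ converges smoothly on this region to a map $F$, which satisfies \eqref{eq:almostiso} with $h$ in place of $h_k$. For $s<a/3$, the unit ball around a point at height $s$ is isometric to a ball of $\HH^4$ by a map which preserves the height. So the second component of $F$ is exactly $s$ there. The first component therefore gives maps $f_s:N\to M$ with
$$|f_s^*h-h_N|_{h_N}\le\omega(s).$$
These are covering maps, because $h_N$ is complete. They lift to diffeomorphisms from Euclidean $\R^3$ to the universal cover of $(M,h)$, whose bi-Lipschitz constants tend to $1$ as $s\to0$. After composing with translations, a subsequence converges to an isometry. Hence $h$ is flat.
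\end{proof}

\begin{remark}\label{rem:tori}
Flat metrics must be excluded in Theorem~\ref{thm:main}, as the following known examples show (see \cite{An03}). The metric
$$\frac{dr^2}{r^2-r^{-1}}+(r^2-r^{-1})\,d\theta^2+r^2|dw|^2,\qquad r\ge1,\quad\theta\in\R/\tfrac{4\pi}{3}\Z,\quad w\in\R^2,$$
is complete and Einstein on $\R^2\times\R^2$, and it is invariant under translations in $(\theta,w)$. Let $\Lambda\subset\R^3$ be a lattice and let $\gamma\in\Lambda$ be primitive. After a similarity of $\R^3$ we have $\gamma=(4\pi/3,0,0)$, and the quotient by $\Lambda/\Z\gamma$ is a filling of $\R^3/\Lambda$. The kernel of $\pi_1(M)\to\pi_1(\overline X)$ is $\Z\gamma$, so we obtain infinitely many types as $\gamma$ varies.
\end{remark}

It remains to control the topology which concentrates at the singular points of a limit. The following is a relative version of the finiteness theorem of \cite{AC,CN} (see also \cite{Ba}). Its proof follows their decomposition into necks and bodies: where the volume ratio does not drop the annuli are products, and each drop lowers the order of the orbifold groups.

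\begin{proposition}\label{prop:caps}
Let $X_k\to Z$ and $\phi_k$ be as in Theorem~\ref{thm:orbifold}. Let $\Omega\subset Z$ be a compact domain with smooth boundary contained in the regular part, and let $\Omega_k\subset X_k$ be the domain bounded by $\phi_k(\partial\Omega)$ which converges to $\Omega$. Then, for all $k,l$ in a suitable subsequence, there is a diffeomorphism $\Omega_k\to\Omega_l$ which equals $\phi_l\circ\phi_k^{-1}$ on the boundary.
\end{proposition}

\begin{proof}
We argue by induction on the largest order $n$ of an orbifold group in $\Omega$. For $n=1$ the maps $\phi_k$ give the conclusion. Let $n\ge2$. The maps $\phi_k$ identify the complements of small balls around the finitely many singular points. So we may assume that $\Omega=\overline B_a(z)$, where $z$ is the only singular point in $\Omega$ and its group $\Gamma$ has order $n$. We may also decrease $a$ at will.

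Fix $\theta$ with $1/n<\theta<1/(n-1)$. Let $r_k$ be the smallest radius such that $\Theta(q_k,r_k)\le\theta$ for some $q_k\in\Omega_k$. Then $r_k>0$, since $X_k$ is smooth and $\theta<1$. By volume convergence and monotonicity, $r_k\to0$ and $q_k\to z$.

Suppose that $t_k\to0$ and $t_k/r_k\to\infty$, and let $(Y,q)$ be a limit of $(X_k,t_k^{-2}g_k,q_k)$. By monotonicity, $1/n\le\Theta(q,r)\le\theta$ for all $r$. Since $\Theta(q,0)$ is the reciprocal of an integer, it equals $1/n$. Thus $\Theta(q,\cdot)$ is constant, and $Y$ is a flat cone with vertex $q$.

Consequently, after decreasing $a$, we can find $L$ with the following property. For large $k$ and every $t\in[Lr_k,a]$, the annulus $B_{2t}(q_k)\setminus B_{t/2}(q_k)$ is, after scaling, smoothly close to an annulus in a flat cone. Moreover, all the minimizing geodesics from $q_k$ to a point of this annulus arrive within angle $\pi/10$ of the radial direction.

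Let $Z'$ be a limit of $(X_k,r_k^{-2}g_k,q_k)$. By the choice of $r_k$, every point of $Z'$ satisfies $\Theta(\cdot,0)\ge\theta$, so all the orbifold groups of $Z'$ have order less than $n$. Let $\Omega'\subset Z'$ be the compact domain bounded by a cross-section of the almost conical annulus at scale $L$, and let $\Omega_k'\subset\Omega_k$ be the corresponding domains. By induction, the $\Omega_k'$ are diffeomorphic to each other along a subsequence.

A partition of unity gives a vector field on the closure of $\Omega_k\setminus\Omega_k'$, transverse to the boundary, along which $d(q_k,\cdot)$ increases at a definite rate. Its flow shows that this region is a product. Hence the $\Omega_k$ are also diffeomorphic to each other.

Fix diffeomorphisms $\Psi_k:\Omega_{k_0}\to\Omega_k$. By Theorem~\ref{thm:mcg}, the diffeomorphisms $\phi_k^{-1}\circ\Psi_k\circ\phi_{k_0}$ of $\partial\Omega\cong S^3/\Gamma$ are isotopic to each other along a further subsequence. Then $\Psi_l\circ\Psi_k^{-1}$ can be modified in a collar so as to equal $\phi_l\circ\phi_k^{-1}$ on the boundary.
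\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplying all the metrics by one fixed conformal factor, we may assume that $R_h\ge0$. If the statement fails, there are $h_k\to h$ in $C^2$ and fillings $X_k$ of $(M,h_k)$ of pairwise different types. Since $h$ is not flat, Proposition~\ref{prop:depth} shows that their depths are bounded by some $T$.

Let $\eps$ and $F_k$ be as in Lemma~\ref{lem:collar}, and set
$$\Omega_k=\{\tilde\rho\ge\eps\},\qquad j_k=F_k^{-1}(\,\cdot\,,\eps):M\to\partial\Omega_k.$$
The manifold $\overline X_k$ is obtained from $\Omega_k$ by attaching a collar. So it is diffeomorphic to $\Omega_k$ by a map which equals $j_k$ on $M$. A descending ray from any point of $\Omega_k$ meets $\partial\Omega_k$ within length $\log(8T/\eps)$, and the maps $j_k$ are uniformly Lipschitz by \eqref{eq:almostiso}. Hence the diameters of the $\Omega_k$ are bounded.

Choose base points on $\partial\Omega_k$. By \eqref{eq:good} and Theorem~\ref{thm:orbifold}, a subsequence of $X_k$ converges to an orbifold $Z$, and we may assume that $\tilde\rho$ converges locally uniformly. The limit set $\Omega=\{\tilde\rho\ge\eps\}$ is compact, and $Z$ is smooth on $\{\tilde\rho\le2\eps\}$. Over $M\times(\eps/2,2\eps)$, the maps $F_k$ and their inverses have uniformly bounded derivatives, so a subsequence converges smoothly to a diffeomorphism. In particular $\phi_k^{-1}\circ j_k$ converges smoothly to a diffeomorphism $j:M\to\partial\Omega$. After composing $\phi_k$ with diffeomorphisms which tend to the identity, we may assume that $\phi_k\circ j=j_k$.

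Proposition~\ref{prop:caps} now gives $k\ne l$ and a diffeomorphism $\Omega_k\to\Omega_l$ which equals $j_l\circ j_k^{-1}$ on the boundary. Thus $X_k$ and $X_l$ have the same type, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The sphere carries no flat metric, so $\mathcal K$ is covered by finitely many of the neighborhoods given by Theorem~\ref{thm:main}. Hence there are finitely many possibilities for $N$ minus a ball. By Theorem~\ref{thm:mcg}, each of them leads to finitely many manifolds $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
All the constants in this proof depend only on $K$. Let $\eps=\eps_0/100$ and $\Omega=\{\tilde\rho\ge\eps\}$. By \eqref{eq:good}, $\tilde\rho$ has no critical point in $\{\tilde\rho\le\eps\}$, so $\Omega$ is a smooth compact domain and a deformation retract of $X$.

By Lemma~\ref{lem:riccati}(a), the depth is at most $\sqrt{24K}$. So every point is at bounded distance from $\{\rho\le\eps_0\}$, and \eqref{eq:good} together with the Bishop--Gromov inequality gives $\vol B_{1/2}(p)\ge c$ for all $p\in X$. If $p\in\Omega$, this ball is contained in $\{\rho\ge\eps/16\}$. By Lemma~\ref{lem:riccati}(c), a maximal $1$-separated subset of $\Omega$ has at most $C\vol(M,h)$ points, and the unit balls around them cover $\Omega$.

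On each of these balls $\int|\Rm|^2\le C$, by Theorem~\ref{thm:orbifold}. By \eqref{eq:good}, each of them meets $\partial\Omega$ in a set of bounded area, and both the curvature of $g$ and the second fundamental form are bounded along $\partial\Omega$. The Chern--Gauss--Bonnet formula therefore gives
$$|\chi(X)|=|\chi(\Omega)|\le C\int_\Omega|\Rm|^2+C\,{\rm area}(\partial\Omega)\le C\vol(M,h).$$

By Theorem~\ref{thm:wy}, the pair $(\overline X,M)$ is $1$-connected. Poincar\'e--Lefschetz duality, with twisted coefficients if $X$ is not orientable, gives $b_3(X)=b_4(X)=0$. Moreover $b_1(X)\le b_1(M)\le C\vol(M,h)$, since $M$ has a cover of bounded multiplicity by at most $C\vol(M,h)$ convex balls of equal radius. Finally $b_2(X)=\chi(X)-1+b_1(X)$, and the conclusion follows because $\vol(M,h)\ge c$.
\end{proof}

\end{document}
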